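\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\gam}{\Gamma}
\newcommand{\B}{\mathbf{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\Sal}{Sal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tot}{Tot}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[Homological expanders and RAAGs]{Homological expanders and right-angled Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

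\begin{abstract}
This article constructs homological expanders in every codimension. For each $q\geq 1$, we produce closed simply connected $(2q+4)$--manifolds of bounded geometry and arbitrarily large volume, such that every continuous map to a $q$--dimensional polyhedron has a fiber on which the restriction of the second rational cohomology has rank proportional to the volume. We prove the same for the first cohomology of negatively curved manifolds of dimension $q+2$, which is the least possible dimension. The construction grows out of a higher dimensional version of the correspondence between expander graphs and right-angled Artin groups. We compute the cohomological width of a right-angled Artin group from its flag complex, and deduce an intrinsic group-theoretic characterization of topological expanders.
\end{abstract}

\maketitle

\section{Introduction}

Any continuous map from an expander graph to the line has a fiber which meets a definite proportion of the edges. Gromov~\cite{Gro09,Gro10} made this fact the starting point of a program, whose goal is to find spaces for which every map to a target of dimension $q$ has a large fiber. If a fiber is measured by the number of simplices that it meets, then examples of bounded degree are known for every $q$~\cite{KKL,EK,DKW}. If it is measured by volume, then Riemannian examples with $q=2$ can be found in~\cite{BS,FL}. This paper concerns another measure considered by Gromov, namely homology. The results just quoted give no information about it, since a fiber of large volume can be contractible.

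Let $X$ be a compact polyhedron. Its \emph{cohomological width} in degree $k$ and codimension $q$ is
\[
w^k_q(X)=\min_{f\colon X\to Y}\ \max_{y\in Y}\ \rank\left[H^k(X;\Q)\to H^k(f^{-1}(y);\Q)\right],
\]
where $f$ ranges over continuous maps to polyhedra $Y$ of dimension at most $q$, and where we use \v{C}ech cohomology. This number depends only on the homotopy type of $X$.

A sequence of closed Riemannian $n$--manifolds $M_i$ has \emph{bounded geometry} if their sectional curvatures are uniformly bounded and their injectivity radii are bounded away from zero. The sum of the Betti numbers of $M_i$ is then at most a constant multiple of $\vol(M_i)$. We call the sequence a \emph{homological expander family} in codimension $q$ if $\vol(M_i)\to\infty$ and $w^k_q(M_i)\geq c\vol(M_i)$ for some $k$ and some $c>0$. For such a family, every map to $\R^q$ has a single fiber which detects a definite proportion of all the cohomology of $M_i$.

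For maps to the line, Gromov built simply connected $6$--manifolds with this behavior out of expander graphs~\cite[Section 4]{Gro10}. Our main result gives such manifolds in every codimension.

\begin{thm}\label{thm:main}
Let $q\geq1$ and $n\geq 2q+4$. There is a constant $c>0$ and a sequence of closed simply connected Riemannian $n$--manifolds $M_i$ of bounded geometry such that $\vol(M_i)\to\infty$ and
\[w^2_q(M_i)\geq c\vol(M_i).\]
\end{thm}

Allowing a fundamental group, we reach the optimal dimension.

\begin{thm}\label{thm:neg}
Let $q\geq 1$, $n\geq q+2$ and $\epsilon>0$. There is a closed Riemannian $n$--manifold $M$ with sectional curvatures in $[-1-\epsilon,-1]$, a constant $c>0$, and a sequence of connected finite covers $M_i$ of $M$ such that $\vol(M_i)\to\infty$ and
\[w^1_q(M_i)\geq c\vol(M_i).\]
\end{thm}

The conclusion of Theorem~\ref{thm:neg} is impossible for $n\leq q+1$, and that of Theorem~\ref{thm:main} is impossible for $n\leq 2q+1$ (Proposition~\ref{prop:sharp}). We do not settle the simply connected case in dimensions $2q+2$ and $2q+3$.

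The model for both constructions is the \emph{right-angled Artin group} $A(\gam)$ of a finite simplicial graph $\gam$, which has one generator for each vertex and one commutation relation for each edge. Flores, Kahrobaei and Koberda~\cite{FKK} recovered the Cheeger constant of $\gam$ from the cup product on $H^1(A(\gam))$, and so characterized expander graphs without reference to generators of $A(\gam)$. They saw no comparable link with higher dimensional expanders~\cite[Section 4.3]{FKK}. Cohomological width supplies one. We write $w_q(A(\gam))$ for the width $w^1_q$ of a finite classifying space of $A(\gam)$, which is an invariant of the abstract group. The two notions of expansion in the next statement are defined in Subsection~\ref{ss:hdx}.

\begin{thm}\label{thm:raag}
Let $q\geq 1$, and let $\{\gam_i\}_{i\in\N}$ be finite simplicial graphs of bounded valence whose numbers of vertices tend to infinity. The flag complexes of the $\gam_i$ form a topological expander family in codimension $q$ if and only if
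\[\liminf_{i\to\infty}\frac{w_q(A(\gam_i))}{\rank A(\gam_i)}>0.\]
These conditions hold whenever the $\gam_i$ are the $1$--skeleta of a $q$--dimensional cosystolic expander family.
\end{thm}

The hypotheses on valence and on the number of vertices are themselves intrinsic to the groups, by~\cite{FKK}. The equivalence comes from an exact combinatorial formula for $w_q(A(\gam))$, valid for every graph (Theorem~\ref{thm:formula}).

Earlier lower bounds for cohomological width with $q\geq2$ mostly concern tori and products of spheres. Gromov obtained such bounds from cup length~\cite[Section 4.2]{Gro10}, and suggested that homological fillings and minimal models could give more~\cite[Sections 4.1 and 4.13]{Gro10}. Alagalingam~\cite{Ala} carried out part of this plan. He proved that a map from the $N$--torus to a $q$--manifold has a fiber of rank at least $N-q$ in degree one (see also~\cite{FL}), and he proved the analogous bound for $(S^k)^N$ when $k$ is odd and $N\leq k-2$. We remove the last restriction in Corollary~\ref{cor:products}. In these examples the dimension grows with $N$. Passing to a skeleton fixes the dimension, but the $(q+1)$--skeleton of the $N$--torus has about $N^{q+1}$ cells and first Betti number $N$. We know of no published bound for $w^k_q$ with $q\geq 2$ that is linear in the volume. For $3$--manifolds and maps to the line, a related result is the linear growth of Heegaard genus in expanding towers~\cite{Lac}.

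The proof has three steps. First, we show that a cosystolic expander carries a coherent system of chains avoiding any small set of vertices. This is a higher dimensional form of the havens of Seymour and Thomas~\cite{ST}. Second, we pass from small sets of vertices to arbitrary small subspaces of homology, which is the difficulty that~\cite{FKK} and~\cite{Gro10} face for $q=1$. We read a haven as a chain map out of a Taylor resolution, and use a depth estimate to show that a twisted cup product of the kind introduced by Schwarz and Berstein~\cite{Sch,Ber} is nonzero. Third, we show that all the twisted cohomology of a complex can be detected on a closed manifold of any larger dimension.

Section~\ref{sec:defs} collects definitions and the known results that we need about expanders. Section~\ref{sec:raag} computes the width of a right-angled Artin group. Section~\ref{sec:havens} contains the first two steps above. Section~\ref{sec:manifolds} contains the third, together with the proofs of the theorems.

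\section{Width and higher dimensional expanders}\label{sec:defs}

Chains and cohomology have rational coefficients unless we say otherwise. The \emph{degree} of a simplicial complex is the largest number of simplices containing a given vertex.

\subsection{Cohomological width}
With $k$ fixed, the \emph{rank} of a subset $U\subset X$ is the rank of $H^k(X)\to H^k(U)$.

\begin{lem}\label{lem:cover}
Let $X$ be a compact polyhedron.
\begin{enumerate}
\item We have $w^k_q(X)\leq r$ if and only if $X$ has a finite open cover of multiplicity at most $q+1$ by sets of rank at most $r$. The cover can be taken to be a union of $q+1$ families, each consisting of disjoint sets.
\item If a map $g\colon X\to X'$ of compact polyhedra is surjective on $H^k$, then $w^k_q(X)\leq w^k_q(X')$. In particular, width is a homotopy invariant.
\end{enumerate}
\end{lem}
\begin{proof}
Let $f\colon X\to Y$ have fibers of rank at most $r$. We may take $Y$ to be compact. By continuity of \v{C}ech cohomology, each point of $Y$ has a neighborhood whose preimage has rank at most $r$. Triangulate $Y$ finely, pull back the open stars of the vertices of the barycentric subdivision, and group them by the dimension of the corresponding simplex. Conversely, each fiber of the canonical map from $X$ to the nerve of a cover lies in a member of the cover. For the second claim, note that the rank of $g^{-1}(U)$ is at most the rank of $U$.
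\end{proof}

\begin{rem}
If $X$ is aspherical and $\pi_1(X)$ acts simplicially on a contractible $q$--dimensional complex $Y$, then the stabilizer of some simplex needs at least $w^1_q(X)$ generators. To see this, choose an equivariant map from the universal cover of $X$ to $Y$, pull back the open stars in the barycentric subdivision, and project their components to $X$. We obtain a cover of multiplicity at most $q+1$, and the fundamental group of each member maps into a stabilizer. Theorems~\ref{thm:neg} and~\ref{thm:raag} therefore restrict the low dimensional actions of the groups involved.
\end{rem}

\subsection{Topological and cosystolic expander families}\label{ss:hdx}
Let $L$ be a finite simplicial complex with vertex set $V$, and put $N=|V|$. We write $o_q(L)$ for the least $s$ such that some null-homotopic map from $L$ to a polyhedron of dimension at most $q$ has every fiber meeting at most $s$ closed simplices.

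\begin{defin}
Complexes $L_i$ of bounded degree, with $N_i\to\infty$ vertices, form a \emph{topological expander family in codimension $q$} if $\liminf o_q(L_i)/N_i>0$.
\end{defin}

Gromov's overlap property is the same requirement for the single target $\R^q$, and so it follows from ours.

For a cochain $z$, let $|z|$ be the number of simplices on which $z$ is nonzero.

\begin{defin}\label{def:cosys}
An $m$--dimensional complex $L$ is an \emph{$\epsilon$--cosystolic expander} if the following hold for every finite dimensional rational vector space $G$ and every $0\leq j<m$.
\begin{enumerate}
\item Each coboundary $z\in C^{j+1}(L;G)$ equals $\delta y$ for some $y$ with $|y|\leq|z|/\epsilon$.
\item Each cocycle $z\in C^j(L;G)$ with $|z|\leq\epsilon N$ is a coboundary. For $j=0$ this means that $z=0$.
\end{enumerate}
A \emph{cosystolic expander family} is a sequence of such complexes, with $m$ and $\epsilon$ fixed, with bounded degree, and with $N\to\infty$.
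\end{defin}

The following statement assembles known results.

\begin{thm}\label{thm:known}
For each $m\geq2$ there is a finite connected $m$--dimensional simplicial complex $L$ and an $\epsilon>0$ such that:
\begin{enumerate}
\item Every connected finite cover of $L$ is an $\epsilon$--cosystolic expander.
\item The group $\pi_1(L)$ is infinite, torsion-free and residually finite, and each of its nontrivial normal subgroups has finite index.
\end{enumerate}
\end{thm}

Indeed, let $p$ be a large prime and let $\Pi$ be a cocompact lattice in $\mathrm{PGL}_{m+2}(\Q_p)$, which exists by~\cite{BH}. It is finitely generated and linear, hence residually finite. After passing to a subgroup of finite index, $\Pi$ is torsion-free and the quotient of the Bruhat--Tits building by $\Pi$ is an $(m+1)$--dimensional simplicial complex with the same links as the building. Let $L$ be its $m$--skeleton. The last assertion in (2) is the normal subgroup theorem of Margulis~\cite{Mar}.

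For (1) we use the criterion of Evra and Kaufman~\cite{EK}, as extended to an arbitrary abelian group $G$ by Kaufman and Mass~\cite{KM}; see also~\cite{DD}. It applies to an $(m+1)$--dimensional complex of bounded degree whose proper links are $\beta$--coboundary expanders over $G$, and which is a $\lambda$--local spectral expander with $\lambda$ small in terms of $m$ and $\beta$. The conclusion is that the $m$--skeleton satisfies the two conditions of Definition~\ref{def:cosys} for $G$, with a constant depending only on these data. (The weighted norms in these papers are comparable to $|z|/N$, since the degree is bounded.) Our links are spherical buildings, for which $\beta$ does not depend on $p$~\cite{LMM,KM}. Moreover, $\lambda\to0$ as $p\to\infty$, uniformly over connected quotients~\cite{EK,Opp}. We apply the criterion once, to $\bigoplus_{\N}\Q$, of which every finite dimensional $G$ is a retract.

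\section{The width of a right-angled Artin group}\label{sec:raag}

Let $\gam$ have vertices $1,\ldots,N$ and flag complex $L$. The \emph{Salvetti complex} $\Sal(\gam)\subset(\R/\Z)^N$ consists of the points whose nonzero coordinates are indexed by a clique. It is a classifying space for $A(\gam)$, and the $N$ coordinate maps to the circle give a basis of its first cohomology.

Let $C(\gam)\subset[0,1]^N$ be defined by the same condition on coordinates. Radial projection identifies $L$ with the set of points of $C(\gam)$ having some coordinate equal to $1$, and $C(\gam)$ is the cone on this set. A subset of $C(\gam)$ \emph{crosses} the vertex $j$ if it meets both $\{x_j=0\}$ and $\{x_j=1\}$, as in the Lebesgue covering theorem. Let $\lambda_q(\gam)$ be the least $r$ such that some map from $C(\gam)$ to a polyhedron of dimension at most $q$ has every fiber crossing at most $r$ vertices.

\begin{thm}\label{thm:formula}
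For every $\gam$ and $q$, we have $w_q(A(\gam))=\lambda_q(\gam)$.
\end{thm}
\begin{proof}
Applying $t\mapsto 2\operatorname{dist}(t,\Z)$ in each coordinate folds $\Sal(\gam)$ onto $C(\gam)$. If a subset of $C(\gam)$ does not cross $j$, then the $j^{th}$ coordinate omits a point of the circle on its preimage, and the corresponding class vanishes there. Hence $w_q(A(\gam))\leq\lambda_q(\gam)$.

For the converse, put $r=w_q(A(\gam))$, and take a cover $\{U_i\}$ of $\Sal(\gam)$ as in Lemma~\ref{lem:cover}. The vectors $a\in\Z^N$ for which $t\mapsto a\cdot t\in\R/\Z$ lifts to a real valued function on $U_i$ form a subgroup of rank at least $N-r$. By row reduction, this subgroup contains $N-r$ vectors whose last nonzero entries are in distinct positions. Fix lifts $\varphi_{i,a}\colon U_i\to\R$ for these vectors. After shrinking the cover, all of these functions are bounded in absolute value by a constant $\kappa$.

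For large $t$, define $e\colon C(\gam)\to\R^N$ by $e(x)=(tx_1,t^2x_2,\ldots,t^Nx_N)$. Its reduction $\bar e$ modulo $\Z^N$ takes values in $\Sal(\gam)$. On $\bar e^{-1}(U_i)$, the $N-r$ functions $a\cdot e-\varphi_{i,a}\circ\bar e$ are continuous and integer valued, so their common level sets partition $\bar e^{-1}(U_i)$ into open sets. Together, these level sets form a cover of $C(\gam)$ of multiplicity at most $q+1$.

Suppose that $x$ and $x'$ lie in one level set, and let $j$ be the last nonzero position of one of the chosen vectors $a$. Then $|a\cdot(e(x)-e(x'))|\leq2\kappa$, whence
\[|x_j-x'_j|\leq t^{-j}\Big(2\kappa+\sum_{l<j}|a_l|t^l\Big)<1\]
for $t$ large enough. Each level set thus crosses at most $r$ vertices. Mapping to the nerve of a finite subcover gives $\lambda_q(\gam)\leq r$.
\end{proof}

\begin{cor}\label{cor:overlap}
If $L$ has degree at most $\Delta$, then
\[\Delta^{-1}w_q(A(\gam))\leq o_q(L)\leq\Delta\,(w_q(A(\gam))+\Delta).\]
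\end{cor}
\begin{proof}
The null-homotopic maps on $L$ are the restrictions of maps on $C(\gam)$. Let $F$ be a nonempty fiber of a map on $C(\gam)$. If $F$ crosses $j$, then it meets a simplex of $L$ containing $j$. Since a simplex has at most $\Delta$ vertices, the first inequality follows.

Every closed simplex of $L$ meeting $F$ has a vertex $j$ such that $F$ meets $\{x_j=1\}$. If $F$ does not cross such a $j$, then $x_j>0$ on all of $F$. The vertices with the latter property form a clique, so there are at most $\Delta$ of them. This gives the second inequality.
\end{proof}

\section{Havens and cup products}\label{sec:havens}

\subsection{Havens in cosystolic expanders}
Fix an integer $h\geq0$. In this section $\B=(B_0,\ldots,B_j)$ denotes a tuple of subsets of $V$, each of size at most $h$, with repetitions and empty sets allowed. We write $\cap\B$ for their intersection, and $\partial_i\B$ for the tuple with $B_i$ omitted.

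\begin{defin}
An \emph{$m$--haven of order $h$} in $L$ assigns to each tuple $\B$ with $0\leq j\leq m$ a chain $c(\B)\in C_j(L)$, in such a way that:
\begin{enumerate}
\item No simplex of $c(\B)$ has a vertex in $\cap\B$.
\item If $j=0$, then the coefficients of $c(\B)$ sum to $1$.
\item If $j\geq1$, then $\partial c(\B)=\sum_i(-1)^ic(\partial_i\B)$.
\end{enumerate}
\end{defin}

The first two conditions force $h<N$.

\begin{prop}\label{prop:haven}
An $\epsilon$--cosystolic expander $L$ of dimension $m\geq1$ and degree at most $\Delta$ has an $m$--haven of order $\lfloor c_0N\rfloor$, where $c_0>0$ depends only on $m$, $\epsilon$ and $\Delta$.
\end{prop}
\begin{proof}
Let $C$ be the complex $C^*(L)$ with its top term replaced by $\delta C^{m-1}(L)$. If $f$ is a linear map into $C$, let $|f|$ be the number of simplices on which some element of the image is nonzero. If the source of $f$ is a finite dimensional cochain complex and $f$ has degree $-j$, put $Df=f\delta-(-1)^j\delta f$. Then $D^2=0$.

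\emph{Claim. If $Df=0$ and $|f|\leq\epsilon N$, then $f=Dg$ for some $g$ with $|g|\leq(1+1/\epsilon)|f|$.}

Split the source of $f$ as a graded vector space $H\oplus U\oplus\delta U$, where $\delta$ is zero on $H$ and injective on $U$. Set $g=0$ on $U$, and $g(\delta u)=f(u)$ for $u\in U$. The restriction of $f$ to $H^l$ is a cocycle on $L$ of degree $l-j$, with coefficients in the dual of $H^l$. It is a coboundary: this holds by the definition of $C$ if $l-j=m$, and by Definition~\ref{def:cosys}(2) otherwise. We define $g$ on $H^l$ as $(-1)^j$ times the primitive supplied by Definition~\ref{def:cosys}(1), or as zero if $l\leq j$. Then $Dg=f$ on each of the three summands, and the claim follows.

For $B\subset V$, let $C_B\subset C$ be the subcomplex of cochains supported on simplices with a vertex in $B$. Put $h=\lfloor c_0N\rfloor$. We construct maps $\phi_\B\colon C/C_{\cap\B}\to C$ of degree $-j$, by induction on $j\leq m$. The implied constants below depend only on $m$, $\epsilon$ and $\Delta$, so a small enough $c_0$ justifies every use of the claim.

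If $|B|\leq h$, the inclusion $C_B\to C$ has size at most $\Delta h$, and so equals $Dg$ with $|g|=O(h)$. Extend $g$ to a map $C\to C$ of degree $-1$ with the same image, and put $\phi_B=\mathrm{id}-Dg$. This is a cochain map which kills $C_B$ and fixes the constant function $1$, and $|\phi_B-\mathrm{id}|=O(h)$.

For $j\geq 1$, the map $f=\sum_i(-1)^i\phi_{\partial_i\B}$ is defined on $C/C_{\cap\B}$. By induction it satisfies $Df=0$ and $|f|=O(h)$; when $j=1$, the two identity terms cancel. We choose $\phi_\B$ with $D\phi_\B=f$ and $|\phi_\B|=O(h)$.

Fix a vertex $o$, and let $c(\B)$ be the functional $\alpha\mapsto(\phi_\B\alpha)(o)$ on $C^j$. If $j=m$, we extend it to $C^m(L)$ so that it kills all cochains supported on simplices meeting $\cap\B$. This is possible because it already kills those which lie in $C^m$. Thus $c(\B)$ is a $j$--chain avoiding $\cap\B$. The second axiom holds since $\phi_B(1)=1$. The third is the equation $D\phi_\B=f$ on $C^{j-1}$, where $\phi_\B$ vanishes for reasons of degree.
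\end{proof}

\subsection{Twisted cup products}
From now on we fix $q\geq1$, and a positive integer $k$ which is either odd or equal to $2$. Let $\Omega(X)$ be the algebra of rational polynomial forms on a simplicial set $X$~\cite{Sul,BG}. It is graded commutative, and integration gives a quasi-isomorphism to the cochains of $X$. Forms extend from subcomplexes, and they vanish in degrees above the dimension.

Let $R$ be the free graded commutative $\Q$--algebra on symbols $x_v$, for $v\in V$, of degree $1-k$. It is a polynomial algebra for odd $k$ and an exterior algebra for $k=2$. We give each $x_v$ \emph{weight} $1$. A \emph{module} means an $R$--module $\cM=\bigoplus_{w\geq0}\cM_w$ graded by weight, with $\cM_w$ finite dimensional and placed in degree $(1-k)w$. Homomorphisms preserve weight, and $\Hom$ and $\Ext$ are taken in this category. The $x_v$ act on tensor products over $\Q$ as graded derivations.

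Suppose that $X$ is a finite simplicial complex equipped with closed $k$--forms $\omega_v$, for $v\in V$. The element $\theta=\sum_v\omega_vx_v$ of $\Omega(X)\otimes R$ is closed and of degree $1$, so that $\theta^2=0$. We therefore have a complex
\[\Omega(X;\cM)=\Omega(X)\otimes(\cM/\cM_{>q+1}),\qquad\nabla=d+\theta,\]
whose cohomology we denote by $H^*(X;\cM)$. The complex is exact as a functor of $\cM$, and multiplication of forms gives cochain maps
\[\Omega(X;\cM)\otimes\Omega(X;\cM')\to\Omega(X;\cM\otimes\cM').\]
The filtration by weight is finite, and $\nabla$ reduces to $d$ on its quotients. Consequently, a quasi-isomorphism of algebras of forms which respects the $\omega_v$ remains one after twisting. In particular, we may subdivide $X$ barycentrically.

Given a finite nonempty list of subspaces $W_1,\ldots,W_s$ of $R_1$, set
\[P=\bigoplus_iR/(W_i),\qquad I=\ker(P\to\Q),\]
where each summand maps to $\Q$ by the augmentation. There are exact sequences
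\begin{equation}\label{eq:ses}
0\to I^{\otimes(j+1)}\to P\otimes I^{\otimes j}\to I^{\otimes j}\to0.
\end{equation}
Let $b\in H^1(X;I)$ be the image of $1\in H^0(X;\Q)$ under the connecting map for $j=0$. By the Leibniz rule, the connecting map for every $j$ is multiplication by $b$.

\begin{defin}
The complex $X$ is \emph{$r$--essential} if it has closed $k$--forms $\omega_v$, indexed by some finite set $V$, such that $b^{q+1}\neq0$ for every finite nonempty list of subspaces of $R_1$ of dimension at most $r$.
\end{defin}

\begin{lem}\label{lem:LS}
If $X$ is $r$--essential, then $w^k_q(X)>r$.
\end{lem}
\begin{proof}
Suppose that $w^k_q(X)\leq r$. By Lemma~\ref{lem:cover}, after subdividing we can write $X=X_0\cup\cdots\cup X_q$, where each $X_j$ is a disjoint union of subcomplexes of rank at most $r$. Let $X'$ be one of these subcomplexes. The vectors $a\in\Q^V$ for which $\sum a_v\omega_v$ is exact on $X'$ form a subspace of codimension at most $r$. Regarding the $x_v$ as coordinates on $\Q^V$, let $W\subset R_1$ be its annihilator. We take the list of all subspaces $W$ arising in this way.

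On $X'$ we have $\theta\equiv d\eta$ modulo $W$, for some $\eta\in\Omega^{k-1}(X')\otimes R_1$. The element $\eta$ has degree zero, and $e^{-\eta}$ defines a cocycle in $\Omega(X';R/(W))$ which lifts $1$. The exponential is a finite sum because of the truncation in weight. Hence $b$ vanishes on $X'$, and therefore on each $X_j$. Extending a primitive from $X_j$ to $X$, we can represent $b$ by a form which is identically zero on $X_j$. The product of these $q+1$ representatives is zero, so that $b^{q+1}=0$.
\end{proof}

\subsection{A depth estimate}
Let $h<N=|V|$, and let $J\subset R$ be the ideal generated by the products of $N-h$ distinct variables. The next lemma is what allows information about sets of vertices to control arbitrary subspaces.

\begin{lem}\label{lem:depth}
If the subspaces $W_i$ have dimension at most $h-q$, then for $0\leq j\leq q$ we have $\Ext^j(R/J,P\otimes I^{\otimes j})=0$.
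\end{lem}
\begin{proof}
The module $R/J$ has a resolution by finitely generated free modules, so that only finitely many weights of $I^{\otimes j}$ matter. Filtering $I^{\otimes j}$ by weight, we reduce to showing that $\Ext^j(R/J,\cM)=0$, where $\cM$ is $R/(W)$ with its weights raised by some $w\geq0$, and where $\dim W\leq h-q$.

Suppose that $k$ is odd. The zero set of $J$ consists of the points with at most $N-h-1$ nonzero coordinates, and so has dimension $N-h-1$. The ring $R/(W)$ is a polynomial ring in at least $N-h+q$ variables. The image of $J$ in it therefore has height at least $q+1$, and contains a regular sequence of length $q+1$. The vanishing now follows from the characterization of depth by $\Ext$~\cite[Chapter 18]{Eis}.

Suppose that $k=2$. Then $\cM$ is coinduced from the subalgebra $\Lambda W$, starting from the trivial module in weight $N-\dim W+w$. Since $R$ is free over $\Lambda W$, the group $\Ext^j(R/J,\cM)$ is dual to the part of $\Tor_j^{\Lambda W}(\Q,R/J)$ in that weight, which is at least $N-h+q$. On the other hand, $R/J$ lives in weights at most $N-h-1$, and the $j^{th}$ term of the minimal resolution of $\Q$ over $\Lambda W$ is generated in weight $j$. The $\Tor$ group thus lives in weights at most $N-h-1+j<N-h+q$.
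\end{proof}

\subsection{An essential complex}\label{ss:K}
Let $L'$ be the barycentric subdivision of $L$, and let $D_v\subset L'$ be the closed star of $v\in V$. A nonempty collection of the $D_v$ has a common point exactly when the corresponding vertices span a simplex of $L$. Let $Z$ be either $L'$ or the cone on $L'$.

For odd $k$, let $\Sigma_0$ be a point of $\Sigma_1=\Sigma=S^k$, and let $\mu$ range over $\{0,1\}^V$. For $k=2$, let $\Sigma_a=\mathbb{CP}^a\subset\Sigma=\mathbb{CP}^{q+1}$, and let $\mu$ range over $\Z_{\geq0}^V$. Fix an ordered triangulation of $\Sigma$ in which the $\Sigma_a$ are subcomplexes, and a closed form $\omega\in\Omega^k(\Sigma)$ representing the standard generator. Write $|\mu|=\sum\mu_v$. For $|\mu|\leq q+1$, put $\Sigma_\mu=\prod_v\Sigma_{\mu_v}$, and let $Z_\mu$ be the $(q+1-|\mu|)$--skeleton of $Z\cap\bigcap_{\mu_v>0}D_v$. We define
\[K=\bigcup_{|\mu|\leq q+1}Z_\mu\times\Sigma_\mu\ \subset\ Z\times\Sigma^V.\]
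This is a finite simplicial complex of dimension at most $k(q+1)$. Let $\omega_v$ be the pullback of $\omega$ from the factor indexed by $v$. For $k=1$, the complex $K$ is a piece of the Salvetti complex spread out over $Z$. For $k=2$, it stands in the same relation to the Davis--Januszkiewicz space~\cite{DJ}.

\begin{thm}\label{thm:essential}
Let $h\geq q$. Suppose that one of the following holds:
\begin{enumerate}
\item $Z$ is the cone on $L'$, and $L$ has a $q$--haven of order $h$;
\item $Z=L'$, and $L$ has a $(q+1)$--haven of order $h$.
\end{enumerate}
Then the forms $\omega_v$ make $K$ into an $(h-q)$--essential complex.
\end{thm}

We break the proof into two lemmas. Define a chain complex of modules by
\[Q=\bigoplus_\beta\ \beta\otimes R/(x_v:\beta\subset D_v),\]
where $\beta$ runs over the simplices of $Z$, and where the differential is the simplicial boundary combined with the quotient maps. It has an augmentation $Q_0\to\Q$ sending every vertex to $1$. Let $F$ be a free resolution of $R/J$ with $F_0=R$, and let $F_{\leq q+1}$ be the subcomplex of terms of homological degree at most $q+1$.

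\begin{lem}\label{lem:taylor}
There is a chain map $F_{\leq q+1}\to Q$ which sends $1\in F_0$ to an element of augmentation $1$.
\end{lem}
\begin{proof}
We regard the chains $c(\B)$ of the haven as chains of $L'$, by subdivision. For $\B=(B_0,\ldots,B_j)$ with $0\leq j\leq q$, define $g(\B)\in C_{j+1}(Z)$ to be $(-1)^{j+1}$ times the cone on $c(\B)$ in case (1), and $(-1)^{j+1}c(\varnothing,B_0,\ldots,B_j)$ in case (2). To the tuple of length zero we assign the cone point in case (1), and the $0$--chain attached to the set $\varnothing$ in case (2). In both cases,
\begin{equation}\label{eq:cone}
\partial g(\B)=\sum_i(-1)^ig(\partial_i\B)+(-1)^{j+1}c(\B).
\end{equation}

Let $J_\B\subset R$ be the ideal generated by $\prod_{v\notin\cap\B}x_v$. It is the intersection of the ideals $J_{B_i}$, and $J$ is the sum of the $J_B$ with $|B|\leq h$. Form the complex $T$ with $T_0=R$ and $T_{j+1}=\bigoplus_{\B=(B_0,\ldots,B_j)}J_\B$, whose differential is the alternating sum of the inclusions. This is a version of the Taylor complex, and it resolves $R/J$. Indeed, the part of $T$ belonging to a given monomial is the augmented complex of ordered tuples from the collection of those $B$ for which $J_B$ contains the monomial. That complex is exact unless the collection is empty.

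Send $f\in J_\B$ to $g(\B)\otimes f$, and similarly on $T_0$. Each simplex of the subdivided chain $c(\B)$ lies in some $D_v$ with $v\notin\cap\B$, and $x_v$ divides $f$ for such a $v$. Hence $c(\B)\otimes f=0$ in $Q$. By~\eqref{eq:cone}, we have defined a chain map $T_{\leq q+1}\to Q$. It remains to compose with a map of resolutions $F\to T$.
\end{proof}

\begin{lem}\label{lem:compare}
There are maps $H^*(K;\cM)\to H^*(\Hom(F_{\leq q+1},\cM))$ which are natural in $\cM$, commute with connecting maps, and send $1\in H^0(K;\Q)$ to a nonzero class.
\end{lem}
\begin{proof}
Write $\omega^\mu=\prod_v\omega_v^{\mu_v}$, using a fixed order on $V$. This form vanishes on $\Sigma_\nu$ unless $\mu\leq\nu$ coordinatewise, in which case $Z_\nu\subset Z_\mu$. We thus have a map of differential algebras
\[\mathcal A=\bigoplus_{|\mu|\leq q+1}\Omega(Z_\mu)\,\omega^\mu\longrightarrow\Omega(K).\]
The space $K$ has a cell structure with closed cells $\beta\times\Sigma_\nu$, for $\beta$ a simplex of $Z_\nu$. Its cellular cochain complex is the sum of the $C^*(Z_\nu)$, shifted in degree by $k|\nu|$. The integral of $\alpha\omega^\mu$ over $\beta\times\Sigma_\nu$ is $\pm\int_\beta\alpha$ if $\mu=\nu$, and is zero otherwise. So $\mathcal A\to\Omega(K)$ is a quasi-isomorphism, and we may compute $H^*(K;\cM)$ using $\mathcal A$.

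The terms $\Omega(Z_\mu)\omega^\mu\otimes\cM_w$ with $w=|\mu|$ form a direct summand of the twisted complex. Projecting to this summand and integrating over the simplices of $Z$, we obtain a cochain map to
\begin{equation}\label{eq:small}
\bigoplus_{|\mu|\leq q+1}C^*(Z_\mu)\,\omega^\mu\otimes\cM_{|\mu|},
\end{equation}
with differential $\delta+\theta$.

Now $R/(x_v:\beta\subset D_v)$ has a standard free resolution, which is the Koszul complex for odd $k$ and the Cartan complex for $k=2$. It has a generator $e_\mu$, of weight and homological degree $|\mu|$, for each $\mu$ supported on $\{v:\beta\subset D_v\}$. The boundary of $e_\mu$ is $\sum_{\mu_v>0}\pm x_ve_{\mu-1_v}$. Replacing $\beta$ by a face enlarges this resolution, so these resolutions assemble into a complex of free modules $\widetilde Q$, with basis $\beta\otimes e_\mu$. The natural map $\widetilde Q\to Q$ is a surjective quasi-isomorphism, as one sees by filtering by $\dim\beta$. The generator $\beta\otimes e_\mu$ has degree at most $q+1$ exactly when $\beta\subset Z_\mu$. Therefore~\eqref{eq:small} is the complex $\Hom(\widetilde Q_{\leq q+1},\cM)$.

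Since $F_{\leq q+1}$ is a bounded complex of free modules, the map of Lemma~\ref{lem:taylor} lifts to $\widetilde Q$, and it lands in $\widetilde Q_{\leq q+1}$. Precomposition with this lift gives the required maps. They commute with connecting maps because each complex in the construction is exact as a functor of $\cM$. The class $1$ goes to the augmentation $F_0\to\Q$, which is nonzero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:essential}]
Take a list of subspaces of dimension at most $h-q$, and put $\mathcal H^j(\cM)=H^j(\Hom(F_{\leq q+1},\cM))$. For $j\leq q$ this is $\Ext^j(R/J,\cM)$. By Lemma~\ref{lem:depth}, the connecting maps
\[\mathcal H^0(\Q)\to\mathcal H^1(I)\to\cdots\to\mathcal H^{q+1}(I^{\otimes(q+1)})\]
of the sequences~\eqref{eq:ses} are all injective. Lemma~\ref{lem:compare} then shows that $b^{q+1}$ has nonzero image in the last group.
\end{proof}

\begin{cor}\label{cor:products}
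\leavevmode
\begin{enumerate}
\item If $L$ has a $q$--haven of order $h$ and $1$--skeleton $\gam$, then $w_q(A(\gam))>h-q$.
\item If $k$ is odd and $N>q$, then $w^k_q((S^k)^N)=N-q$.
\end{enumerate}
\end{cor}
\begin{proof}
For (1) we may assume $h\geq q$. Take $k=1$ and let $Z$ be the cone. The forms $\omega_v$ are pulled back along the projection $K\to\Sal(\gam)\subset\Sigma^V$, so $\Sal(\gam)$ is $(h-q)$--essential. Now apply Lemma~\ref{lem:LS}.

For (2), let $L$ be a simplex with $N$ vertices, and choose a vertex $v(B)\notin B$ for each proper subset $B$. The chains $[v(B_0),\ldots,v(B_j)]$ form a haven of order $N-1$, and the lower bound follows as before. The upper bound comes from applying a height function to each of $q$ factors.
\end{proof}

\section{From complexes to manifolds}\label{sec:manifolds}

\subsection{Split maps}
A complex of dimension $m$ is rarely a retract of a manifold of dimension $m+1$ or $m+2$. For our purposes, a local retraction on cochains is enough.

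\begin{defin}
A simplicial map $f\colon X\to K$ of finite complexes is \emph{split} if there are cochain maps $\rho_\sigma\colon\Omega(f^{-1}\sigma)\to C^*(\sigma)$, one for each closed simplex $\sigma$ of $K$, which commute with restriction to faces and send $1$ to $1$.
\end{defin}

The pullback of a split map to a finite cover of $K$ is again split.

\begin{lem}\label{lem:split}
If $f\colon X\to K$ is split and $K$ is $r$--essential, then $X$ is $r$--essential.
\end{lem}
\begin{proof}
We pull back the forms $\omega_v$, and show that $f^*$ is injective on $H^*(K;\cM)$ for every module $\cM$. If $\mathcal G$ is a contravariant functor from the simplices of $K$ to cochain complexes, let $\Tot\mathcal G$ be its homotopy limit, that is, the total complex of $\bigoplus_{\sigma_0\subsetneq\cdots\subsetneq\sigma_j}\mathcal G(\sigma_0)$. This construction preserves quasi-isomorphisms. Put $\mathcal F(\sigma)=\Omega(\sigma;\cM)$. The natural maps
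\begin{gather*}
\Omega(K;\cM)\to\Tot\mathcal F,\qquad \mathcal F(\sigma)\to C^*(\sigma)\otimes\mathcal F(\sigma),\\
\Omega(f^{-1}\sigma)\otimes\mathcal F(\sigma)\to\Omega(f^{-1}\sigma;\cM)
\end{gather*}
are quasi-isomorphisms. Indeed, the weight filtration reduces this to $\cM=\Q$. In that case the first is the usual computation of cohomology from the closed simplices, and the other two hold because $\sigma$ is contractible.

Suppose that $f^*\xi=0$. By the third quasi-isomorphism, $1\otimes\xi$ is trivial in the cohomology of $\Tot(\Omega(f^{-1}\,\cdot\,)\otimes\mathcal F)$. Applying $\rho\otimes1$, we see that it is trivial in the cohomology of $\Tot(C^*\otimes\mathcal F)$. The first two quasi-isomorphisms now give $\xi=0$.
\end{proof}

\begin{prop}\label{prop:realize}
Let $K$ be a finite connected simplicial complex, and let $n>\dim K$. There is a simplicial set $E$ containing $K$, a retraction $\pi\colon E\to K$, and a nonzero class $\iota\in H^n(E)$ with the following properties.
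\begin{enumerate}
\item Let $X$ be a closed oriented smooth $n$--manifold, and let $g\colon X\to|E|$ satisfy $\langle g^*\iota,[X]\rangle\neq0$. Let $X^\circ$ be obtained from $X$ by removing the interior of a compact submanifold of codimension zero, possibly empty, which $g$ maps into $K$. Then $\pi g\colon X^\circ\to K$ is homotopic to a split map, for a suitable triangulation of $X^\circ$.
\item If $n\geq\dim K+2$, then $\pi_1(K)\to\pi_1(E)$ is an isomorphism.
\end{enumerate}
\end{prop}
\begin{proof}
Order the vertices of $K$, so that it becomes a simplicial set. Let $\cV$ be the simplicial vector space whose $l$--simplices are the linear maps $a\colon C_*(K)\to\Omega(\Delta^l)$ which send $j$--chains to $(n-j)$--forms and satisfy $da=a\partial$. For a simplex $\tau$ of $K$, let $\cV_\tau\subset\cV$ consist of the maps vanishing on all simplices that do not contain $\tau$. Replacing $\tau$ by a face enlarges $\cV_\tau$. Put
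\[E=\bigcup_\tau\tau\times\cV_\tau\ \subset\ K\times\cV.\]
We identify $K$ with $K\times0$, and let $\pi$ be the projection. For each oriented simplex $\sigma$, the rule $a\mapsto a(\sigma)$ defines a form $u(\sigma)\in\Omega^{n-\dim\sigma}(E)$. We have $du(\sigma)=u(\partial\sigma)$, and $u(\sigma)$ vanishes on every simplex of $E$ whose image under $\pi$ is not contained in $\sigma$. Let $\iota$ be the class of $u(v)$, for a vertex $v$. It does not depend on $v$, since $K$ is connected.

To see that $\iota\neq0$, we compute the cohomology of $E$. Let $G_\tau$ be the quotient of $C_*(K)$ by the simplices not containing $\tau$, with $j$--chains placed in cohomological degree $n-j$. It is concentrated in degrees at least $n-\dim K\geq1$. Write $G_\tau$ as a sum of one dimensional complexes and of acyclic two dimensional complexes. This expresses $\cV_\tau$ as a finite product of spaces of closed $i$--forms, which are Eilenberg--MacLane spaces $K(\Q,i)$ with $i\geq n-\dim K$, and of spaces of all $i$--forms, which are contractible~\cite{Sul,BG}. Hence the tautological map from the free graded commutative algebra $\Lambda G_\tau$ to $\Omega(\cV_\tau)$ is a quasi-isomorphism.

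Now form the differential algebra
\[\mathcal B=\bigoplus\Omega(\sigma_1\cap\cdots\cap\sigma_s)\,u(\sigma_1)\cdots u(\sigma_s),\]
where the sum is over the monomials in graded commuting symbols $u(\sigma)$, and where the empty intersection is $K$. The vanishing property of the forms $u(\sigma)$ gives a map $\mathcal B\to\Omega(E)$. Filter both sides by vanishing over the skeleta of $K$. On the associated graded complexes, we obtain the sum over $\tau$ of the maps
\[\Omega(\tau,\partial\tau)\otimes\Lambda G_\tau\to\Omega(\tau\times\cV_\tau,\partial\tau\times\cV_\tau).\]
These are quasi-isomorphisms by the K\"unneth formula, and so $\mathcal B$ computes $H^*(E)$.

The differential of $\mathcal B$ preserves the length $s$ of a monomial. Put $\varepsilon_j=(-1)^{j(j+1)/2}$. On the part of length one and degree $n$, consider the functional
\[\alpha\,u(\sigma)\longmapsto\varepsilon_{\dim\sigma}\int_\sigma\alpha.\]
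It kills coboundaries by the Stokes formula, and it takes the value $1$ on $u(v)$. Thus $\iota\neq0$.

For (1), simplicial approximation lets us assume that $g$ is simplicial for an ordered triangulation of $X$, and that the removed submanifold is a subcomplex which is still mapped into $K$. For $\alpha\in\Omega^j(X)$ and a $j$--simplex $\sigma$ of $K$, set
\[\rho(\alpha)(\sigma)=\frac{\varepsilon_j}{\langle g^*\iota,[X]\rangle}\int_X\alpha\wedge g^*u(\sigma).\]
The Stokes formula shows that $\rho$ is a cochain map, and $\rho(1)=1$. The form $u(\sigma)$ vanishes on $K\times0$ and on the simplices not lying over $\sigma$. So $\rho(\alpha)(\sigma)$ depends only on the restriction of $\alpha$ to $X^\circ\cap(\pi g)^{-1}\sigma$. Since forms extend from subcomplexes, $\rho$ induces the required maps $\rho_\sigma$.

If $n\geq\dim K+2$, then every $\cV_\tau$ is simply connected. Attaching the pieces $\tau\times\cV_\tau$ to $K$ in order of dimension, we obtain (2) from van Kampen's theorem.
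\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:raag}]
The rank of $A(\gam_i)$ is the number of vertices of $\gam_i$, and the flag complexes have bounded degree. The equivalence is therefore given by Corollary~\ref{cor:overlap}. The last assertion follows from Proposition~\ref{prop:haven} and Corollary~\ref{cor:products}.
\end{proof}

The other two theorems share their setup. Let $k\in\{1,2\}$, let $L$ be given by Theorem~\ref{thm:known} with $m=q+1$, and put $\Pi=\pi_1(L)$. Let $K$ be the complex of Subsection~\ref{ss:K} with $Z=L'$. It is connected, it retracts onto $L'$, and $\dim K\leq k(q+1)$.

The construction of $K$ is local over $L'$. Hence, if $\Pi_i<\Pi$ has finite index, the complex $K_i$ built from the corresponding cover of $L$ is the induced cover of $K$. By Proposition~\ref{prop:haven} and Theorem~\ref{thm:essential}, there is a constant $c_1>0$ such that $K_i$ is $\lfloor c_1[\Pi:\Pi_i]\rfloor$--essential once the index is large. Suppose now that $X\to K$ is a split map, and let $X_i$ be the induced cover of $X$. For large index, Lemmas~\ref{lem:split} and~\ref{lem:LS} give
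\begin{equation}\label{eq:linear}
w^k_q(X_i)\geq c_1[\Pi:\Pi_i].
\end{equation}

For $n>\dim K$, take $E$ and $\iota$ from Proposition~\ref{prop:realize}. By Thom's theorem~\cite{Thom}, every integral homology class has a nonzero multiple that is the image of the fundamental class of a closed oriented smooth manifold. There is thus a closed connected oriented smooth $n$--manifold $X$ and a map $g\colon X\to|E|$ with $\langle g^*\iota,[X]\rangle\neq0$.

\begin{proof}[Proof of Theorem~\ref{thm:neg}]
Take $k=1$, so that $n\geq q+2>\dim K$. Ontaneda's theorem~\cite{Ont} provides a closed oriented Riemannian $n$--manifold $M$, with sectional curvatures in $[-1-\epsilon,-1]$, and a map $M\to X$ of nonzero degree. Proposition~\ref{prop:realize}, applied to the composite $M\to|E|$, gives a split map $M\to K$.

Choose subgroups $\Pi_i$ of finite index tending to infinity. The induced covers of $M$ satisfy~\eqref{eq:linear}. The width of a disjoint union is the largest width of a component, so each cover has a component $M_i$ which satisfies~\eqref{eq:linear} as well. Its volume is at most $[\Pi:\Pi_i]\vol(M)$, which gives the required inequality. Finally, $\vol(M_i)\to\infty$ because $b_1(M_i)\geq w^1_q(M_i)\to\infty$.
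\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $k=2$, so that $n\geq\dim K+2$. The complex $K$ is obtained from its retract $L'$ by attaching cells of dimension at least two. Hence $\pi_1(E)=\pi_1(K)=\Pi$. Since $n\geq6$ and $\Pi$ is finitely presented, surgeries on $0$--spheres and circles allow us to assume that $g$ is an isomorphism on fundamental groups. They do not change $g_*[X]$.

Choose an embedded circle in $X$ representing a nontrivial element $\gamma\in\Pi$, with tubular neighborhood $S^1\times D^{n-1}$. After a homotopy, $g$ maps this neighborhood into $K\subset E$. Let $X^\circ$ be the complement of its interior. Then $\pi_1(X^\circ)=\Pi$, and Proposition~\ref{prop:realize} gives a split map $X^\circ\to K$ which is an isomorphism on fundamental groups.

Let $\Pi_i$ be the normal closure of $\gamma^{i!}$ in $\Pi$. It has finite index by Theorem~\ref{thm:known}. Each normal subgroup of finite index contains $\Pi_i$ for all large $i$, so residual finiteness gives $[\Pi:\Pi_i]\to\infty$. For the same reason, the order $\ell_i$ of $\gamma$ in $\Pi/\Pi_i$ tends to infinity. The cover $X_i^\circ$ corresponding to $\Pi_i$ has $[\Pi:\Pi_i]/\ell_i$ boundary components, each a copy of $S^1\times S^{n-2}$. Let $M_i$ be obtained by attaching $D^2\times S^{n-2}$ to each of them.

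The fillings kill every $\Pi$--conjugate of $\gamma^{\ell_i}$. These conjugates generate $\Pi_i$, because $\ell_i$ divides $i!$. So $M_i$ is simply connected. The groups $H^*(M_i,X_i^\circ)$ are concentrated in degrees $2$ and $n$, so that $H^2(M_i)\to H^2(X_i^\circ)$ is surjective. Lemma~\ref{lem:cover} and~\eqref{eq:linear} give
\[w^2_q(M_i)\geq w^2_q(X_i^\circ)\geq c_1[\Pi:\Pi_i]\]
for all large $i$.

It remains to choose the metrics. Fix a metric on $X^\circ$ which is a product near the boundary, the boundary being the product of a circle of length one and a round sphere, and lift it to $X_i^\circ$. Each disk $D^2$ must then have a boundary of length $\ell_i$. We take a disk of circumference $\ell_i/2$ in the hyperbolic plane, followed by a rotationally symmetric collar of bounded width and bounded curvature which ends in a cylinder of circumference $\ell_i$. This disk has area $O(\ell_i)$. With the product metrics on the fillings, the manifolds $M_i$ have bounded geometry, and $\vol(M_i)$ lies between two constant multiples of $[\Pi:\Pi_i]$.
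\end{proof}

\subsection{Restrictions on the dimension}

\begin{prop}\label{prop:sharp}
Let $M$ be a closed smooth $n$--manifold.
\begin{enumerate}
\item If $n\leq q+1$ and $M$ has a triangulation of degree at most $\Delta$, then $w^1_q(M)$ is bounded in terms of $q$ and $\Delta$.
\item If $n\leq2q+1$ and $M$ is simply connected, then $w^k_q(M)=0$ for all $k\geq1$.
\end{enumerate}
\end{prop}
\begin{proof}
For (1), the identity map deals with $n\leq q$. If $n=q+1$, choose a generic map $f\colon M\to\R^q$ which is linear on each simplex. Each fiber is a graph, and is a $1$--manifold away from the $(q-1)$--skeleton. By genericity, $f$ is injective on each $(q-1)$--simplex, and the images of $q+1$ pairwise disjoint $(q-1)$--simplices have no common point. So a fiber meets the $(q-1)$--skeleton in boundedly many points, each of valence at most $\Delta$, and each of its components has bounded first Betti number. These components are the fibers of the Stein factorization of $f$, whose target is a polyhedron of dimension at most $q$.

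For (2), a simply connected complex of dimension at most $2q+1$ has Lusternik--Schnirelmann category at most $q$. That is, it is covered by $q+1$ open sets whose inclusions are null-homotopic. Now apply Lemma~\ref{lem:cover}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ala} M. Alagalingam, \emph{Algebraic filling inequalities and cohomological width}, Algebr. Geom. Topol. \textbf{19} (2019), 2855--2898.

\bibitem{BS} U. Bader and R. Sauer, \emph{Uniform waist inequalities in codimension two for manifolds with Kazhdan fundamental group}, Geom. Funct. Anal. \textbf{36} (2026), 981--997.

\bibitem{Ber} I. Berstein, \emph{On the Lusternik--Schnirelmann category of Grassmannians}, Math. Proc. Cambridge Philos. Soc. \textbf{79} (1976), 129--134.

\bibitem{BH} A. Borel and G. Harder, \emph{Existence of discrete cocompact subgroups of reductive groups over local fields}, J. Reine Angew. Math. \textbf{298} (1978), 53--64.

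\bibitem{BG} A. K. Bousfield and V. K. A. M. Gugenheim, \emph{On PL de Rham theory and rational homotopy type}, Mem. Amer. Math. Soc. \textbf{8} (1976), no. 179.

\bibitem{DJ} M. W. Davis and T. Januszkiewicz, \emph{Convex polytopes, Coxeter orbifolds and torus actions}, Duke Math. J. \textbf{62} (1991), 417--451.

\bibitem{DD} Y. Dikstein and I. Dinur, \emph{Coboundary and cosystolic expansion without dependence on dimension or degree}, arXiv:2304.01608.

\bibitem{DKW} D. Dotterrer, T. Kaufman, and U. Wagner, \emph{On expansion and topological overlap}, Geom. Dedicata \textbf{195} (2018), 307--317.

\bibitem{Eis} D. Eisenbud, \emph{Commutative algebra with a view toward algebraic geometry}, Graduate Texts in Mathematics, vol. 150, Springer, 1995.

\bibitem{EK} S. Evra and T. Kaufman, \emph{Bounded degree cosystolic expanders of every dimension}, J. Amer. Math. Soc. \textbf{37} (2024), 39--68.

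\bibitem{FKK} R. Flores, D. Kahrobaei, and T. Koberda, \emph{Expanders and right-angled Artin groups}, arXiv:2005.06143.

\bibitem{FL} M. Fraczyk and B. Lowe, \emph{Minimal submanifolds and waists of locally symmetric spaces}, arXiv:2412.01510.

\bibitem{Gro09} M. Gromov, \emph{Singularities, expanders and topology of maps. Part 1: Homology versus volume in the spaces of cycles}, Geom. Funct. Anal. \textbf{19} (2009), 743--841.

\bibitem{Gro10} M. Gromov, \emph{Singularities, expanders and topology of maps. Part 2: From combinatorics to topology via algebraic isoperimetry}, Geom. Funct. Anal. \textbf{20} (2010), 416--526.

\bibitem{KKL} T. Kaufman, D. Kazhdan, and A. Lubotzky, \emph{Isoperimetric inequalities for Ramanujan complexes and topological expanders}, Geom. Funct. Anal. \textbf{26} (2016), 250--287.

\bibitem{KM} T. Kaufman and D. Mass, \emph{Unique-neighbor-like expansion and group-independent cosystolic expansion}, Proceedings of ISAAC 2021; arXiv:2211.09482.

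\bibitem{Lac} M. Lackenby, \emph{Heegaard splittings, the virtually Haken conjecture and property $(\tau)$}, Invent. Math. \textbf{164} (2006), 317--359.

\bibitem{LMM} A. Lubotzky, R. Meshulam, and S. Mozes, \emph{Expansion of building-like complexes}, Groups Geom. Dyn. \textbf{10} (2016), 155--175.

\bibitem{Mar} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{Ont} P. Ontaneda, \emph{Riemannian hyperbolization}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{131} (2020), 1--72.

\bibitem{Opp} I. Oppenheim, \emph{Local spectral expansion approach to high dimensional expanders. Part I: Descent of spectral gaps}, Discrete Comput. Geom. \textbf{59} (2018), 293--330.

\bibitem{Sch} A. S. Schwarz, \emph{The genus of a fiber space}, Amer. Math. Soc. Transl. Ser. 2 \textbf{55} (1966), 49--140.

\bibitem{ST} P. D. Seymour and R. Thomas, \emph{Graph searching and a min-max theorem for tree-width}, J. Combin. Theory Ser. B \textbf{58} (1993), 22--33.

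\bibitem{Sul} D. Sullivan, \emph{Infinitesimal computations in topology}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{47} (1977), 269--331.

\bibitem{Thom} R. Thom, \emph{Quelques propri\'et\'es globales des vari\'et\'es diff\'erentiables}, Comment. Math. Helv. \textbf{28} (1954), 17--86.

\end{thebibliography}

\end{document}
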